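# Volume and Dehn invariants classify Euclidean polytopes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two Euclidean polytopes of any dimension are scissors congruent if and only if they have the same volume and Dehn invariants. This was known in dimensions at most four. We also determine the image of the Dehn invariants and prove Goncharov's conjecture on the real Euclidean Dehn complex. The proof uses Steinberg modules, which Charlton, Radchenko and Rudenko also apply to multiple polylogarithms.

## 1. Introduction

Let $\mathcal P(E^n)$ be the abelian group generated by Euclidean $n$-polytopes, modulo cutting and isometries. By Zylev's theorem, two polytopes have the same class exactly when they are scissors congruent [Sa1].

Let $\mathcal S_k$ be the real vector space generated by polyhedral cones in $\mathbb R^k$, modulo cutting, isometries, and cones containing a line. This is the reduced spherical scissors congruence group tensored with $\mathbb R$. We have $\mathcal S_0=\mathbb R$ and $\mathcal S_2=\mathbb R\otimes\mathbb R/\pi\mathbb Z$, and $\mathcal S_k=0$ for odd $k$. For a convex $n$-polytope $P$ and $k<n$, put
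$$D_k(P)=\sum_{\operatorname{codim}\sigma=k}\operatorname{vol}(\sigma)\,[N_\sigma]\in\mathcal S_k,$$
where $N_\sigma$ is the normal cone of the face $\sigma$. Thus $D_0$ is the volume, and the other $D_k$ are the Dehn invariants. Interior angles give equivalent invariants, by polarity.

Write $\Omega^i=\Omega^i_{\mathbb R/\mathbb Q}$ and $\vartheta(\theta)=\cos\theta\,d\sin\theta-\sin\theta\,d\cos\theta$. Sydler [Sy] and Jessen [J1] proved that
$$0\to\mathcal P(E^3)\xrightarrow{(D_0,D_2)}\mathcal S_0\oplus\mathcal S_2\xrightarrow{(0,\vartheta)}\Omega^1\to0\tag{1}$$
is exact. Define $\nabla:\mathcal S_k\to\mathcal S_{k-2}\otimes_{\mathbb R}\Omega^1$ by $\nabla[C]=\sum_F[F]\otimes\vartheta(\theta_F)$. Here $F$ runs over the codimension two faces of the cone $C$, and $\theta_F$ is the dihedral angle at $F$.

**Theorem A.** *For every $n\ge1$, the invariants $D_k$ give an isomorphism*
$$\mathcal P(E^n)\cong\bigoplus_{0\le k<n,\ k\text{ even}}\ker\bigl(\nabla:\mathcal S_k\to\mathcal S_{k-2}\otimes\Omega^1\bigr).$$
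*In particular, polytopes with equal volume and Dehn invariants are scissors congruent.*

**Corollary B.** *(i) Multiplication by a unit interval is an isomorphism $\mathcal P(E^{2m-1})\to\mathcal P(E^{2m})$.*

*(ii) The Dehn complex of $E^n$, with $\mathcal P(E^n)$ placed in degree $0$, has cohomology $\Omega^i$ in degree $i$ when $2i<n$, and no other cohomology.*

Theorem A settles the Euclidean case of the generalized Hilbert's third problem. Part (ii) of the corollary is Goncharov's conjecture over $\mathbb R$ ([G1], [G2, Conjecture 1.1(b)]). We do not treat the spherical or hyperbolic problem.

**Previous results.** The classification is classical for $n\le2$. It is due to Sydler [Sy] for $n=3$ and to Jessen [J2] for $n=4$. Dupont and Sah [DS] reproved (1) homologically. For translations alone, the problem was solved in all dimensions by Jessen–Thorup [JT] and Sah [Sa1], and Dupont [D] found the relations among the invariants. The works [C1, CZ] relate non-Euclidean Dehn complexes to the homology of orthogonal groups. The Euclidean problem for $n\ge5$ is recorded as open in [AB].

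**Method.** Charlton, Radchenko and Rudenko [CRR] prove that an iterated coproduct of polylogarithms is injective. They treat the Steinberg modules of all subspaces as one algebra, use its Koszul complexes, and compute by residues along the lines outside a hyperplane. We use standard facts about Steinberg modules that they recall, and the Dehn invariant plays a role analogous to that of their coproduct.

Section 4 proves Theorem A after stabilizing by products with cubes. Sections 3 and 5 cancel the cubes. The even-dimensional case does not need Section 5. Besides Zylev's theorem, the only results on scissors congruence that we use are (1) and (2) below.

All groups are discrete and all modules are real vector spaces. We often use that group homology vanishes when a central element acts by $-1$.

## 2. Balanced fans

For a real vector space $W$ of dimension $i$, let $\operatorname{St}(W)$ be its Steinberg module and put $A(W)=\operatorname{St}(W)\otimes\det W$. This space is spanned by the symbols
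$$\langle v_1,\dots,v_i\rangle=[v_1,\dots,v_i]\otimes v_1\wedge\dots\wedge v_i,$$
which are symmetric, and homogeneous of degree one in each entry. We use three standard facts [CRR, §§3.1, 3.3, A.1], [D].

* **(S1)** For Euclidean $W$, sending a symbol to $|v_1\wedge\dots\wedge v_i|$ times the cone on the $v_a$ identifies $A(W)$ with the space of cones, modulo cutting and cones containing a line. So $\mathcal S_k=H_0(O(k);A(\mathbb R^k))$.
* **(S2)** There is a coproduct $A(W)\to\bigoplus_{W'\subset W}A(W')\otimes A(W/W')$, given by $\langle v\rangle\mapsto\sum_S\langle v_S\rangle\otimes\langle\bar v_{S^c}\rangle$. Its components $A(W)\to L\otimes A(W/L)$, for lines $L$, are the *residues*.
* **(S3)** The residues along the lines outside a hyperplane of $W$ give an isomorphism $A(W)\cong\bigoplus_LL\otimes A(W/L)$.

Define
$$\mathcal A^{i,j}(V)=\bigoplus_{W\subset V,\ \dim W=i}A(W)\otimes\Lambda^j(V/W),\qquad d(\langle v_1,\dots,v_i\rangle\omega)=\sum_a\langle\dots,\widehat{v_a},\dots\rangle\,v_a\wedge\omega .$$
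Then $d^2=0$, and $d$ is a derivation for the product $\mathcal A(V)\otimes\mathcal A(V')\to\mathcal A(V\oplus V')$.

Let $\mathcal A_k$ be the complex with $\mathcal A^{k-j,j}$ in degree $j$, and put $\mathcal Z_k=H^0(\mathcal A_k)$. We call elements of $\mathcal Z_k(V)$ *fans*. The *walls* of a fan are the $k$-dimensional subspaces on which it has a nonzero component. Note that $\mathcal Z_0=\mathbb R$.

In this notation, the translational theorem [JT, Sa1, D] says that $P\mapsto\sum_\sigma\operatorname{vol}(\sigma)[N_\sigma]$ identifies polytopes in $\mathbb R^n$, modulo cutting and translations, with $\bigoplus_{k<n}\mathcal Z_k(\mathbb R^n)$. The coordinates of this map are the Hadwiger invariants, and $d=0$ expresses Minkowski's relations. Hence
$$\mathcal P(E^n)=\bigoplus_{k<n}\mathcal E_k(n),\qquad\mathcal E_k(n)=H_0(O(n);\mathcal Z_k(\mathbb R^n)).\tag{2}$$
The invariant $D_k$ is induced by the inclusion $\mathcal Z_k\subset\mathcal A^{k,0}$.

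For a real vector space $E$, let $R=\mathbb R[E]$ be its group ring and $J$ the augmentation ideal. For a subspace $W$, let $I_W$ be the ideal generated by the elements $[w]-1$ with $w\in W$. Put $\sigma_t[x]=[tx]$. For a prime $\mathfrak p\subset R$, let $K_{\mathfrak p}$ be the largest subspace $K$ with $I_K\subset\mathfrak p$. It is a proper subspace unless $\mathfrak p=J$.

**Lemma 1.** *The complex $\mathcal A_k(V)$ is a resolution of $\mathcal Z_k(V)$. If $V=H\oplus\mathbb Re$ and $k\ge1$, the residues along the vectors $e+h$ give an exact sequence*
$$0\to\mathcal Z_k(H)\to\mathcal Z_k(V)\to J\otimes\mathcal Z_{k-1}(H)\to0,\qquad J\subset\mathbb R[H].\tag{3}$$
*In particular, $\mathcal Z_k(V)=0$ if $k\ge1$ and $\dim V\le k$.*

*Proof.* By (S3), the quotient $\mathcal A_k(V)/\mathcal A_k(H)$ is the total complex of
$$\bigoplus_{L\not\subset H}L\otimes\mathcal A_{k-1}(V/L)\longrightarrow V/H\otimes\mathcal A_{k-1}(H).\tag{4}$$
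The first term comes from the summands with $W\not\subset H$, and the second from those with $W\subset H$. Identifying each $V/L$ with $H$, this map is the augmentation $\mathbb R[H]\to\mathbb R$ tensored with $\mathcal A_{k-1}(H)$. Now induct on $\dim V$. ∎

**Lemma 2.** *Let $Y$ be a vector space. Let $X=X'/X''$, where $X''\subset X'\subset J\otimes Y$ are $R$-submodules stable under $\sigma_t$ for all integers $t\ne0$. If $X_{\mathfrak p}=0$ for every $\mathfrak p\neq J$, then $X=\bigoplus_{r\ge1}X_r$, where $\sigma_t$ acts on $X_r$ by $t^r$.*

*Proof.* By hypothesis, each $[x]-1$ acts locally nilpotently on $X$. A given element of $X$ is represented in $M=\mathfrak m\otimes Y_0$, where $\dim Y_0<\infty$ and $\mathfrak m$ is the augmentation ideal of a finitely generated subgroup $\Gamma\subset E$.

The module $(X'\cap M)/(X''\cap M)$ is finitely generated over $\mathbb R[\Gamma]$, so a power of $\mathfrak m$ kills it. By the Artin–Rees lemma, it is a subquotient of $\mathfrak m/\mathfrak m^s\otimes Y_0$ for some $s$, compatibly with the $\sigma_t$. The logarithm identifies $\mathfrak m/\mathfrak m^s$ with $\bigoplus_{1\le r<s}\operatorname{Sym}^r(\Gamma\otimes\mathbb R)$, and $\sigma_t$ acts on the $r$th summand by $t^r$. ∎

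## 3. Generators and relations for fans

For a functor $\Phi$ on subspaces, write $\Phi^\circ(V)=\operatorname{colim}_{W\subsetneq V}\Phi(W)$.

**Theorem 3.** *The map $\mathcal Z_k^\circ(V)\to\mathcal Z_k(V)$ is surjective for $\dim V\ge k+2$ and bijective for $\dim V\ge k+3$. Consequently $\mathcal E_k(n-1)\to\mathcal E_k(n)$ is surjective for $n\ge k+2$ and bijective for $n\ge k+3$.*

The consequence holds because an invariant functional on $\mathcal Z_k(\mathbb R^{n-1})$ defines compatible functionals on all proper subspaces of $\mathbb R^n$.

The case $k=0$ is trivial. Assume the theorem for $\Psi=\mathcal Z_{k-1}$.

**Lemma 4.** *Let $K\subsetneq H$, and let $Q$ be the colimit of $\Psi(W)$ over the proper subspaces $W\subset H$ not contained in $K$. Then $Q\to\Psi(H)$ is surjective for $\dim H\ge k+1$ and bijective for $\dim H\ge k+2$.*

*Proof.* For $k=1$, the indexing poset is nonempty in the first case and connected in the second. Let $k\ge2$. Then $\Psi(H)$ is generated by the spaces $\Psi(W)$ with $\dim W=k$, subject to relations lying in subspaces of dimension $k+1$.

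We use the following construction. Suppose given a space $U$, a vector $\ell\notin U$, and forms $h_i\in U^*$ whose kernels are distinct hyperplanes $W_i$. For a set $S$ of indices, put
$$g_S(u)=u+\sum_{i\in S}h_i(u)\,\ell .$$
Then $g_S=g_{S\cup\{i\}}$ on $W_i$. If the $h_i$ are scaled generically, then $g_SU\ne U$ for $S\neq\emptyset$.

*Surjectivity.* Let $x\in\Psi(W)$ with $\dim W=k$, and let $\ell\notin W$. Apply the construction to $U=W$ and the walls of $x$. This gives $\sum_S(-1)^{|S|}g_Sx=0$. So $x$ is a sum of fans in other hyperplanes of $W+\mathbb R\ell$. When $W\subset K$, take $\ell\notin K$.

*Injectivity.* For $U\supset W$ of dimension $k+1$ with $U\not\subset K$, let $[x]_U\in Q$ be the class of $x\in\Psi(U)$. These classes span $Q$. It suffices to show that they are independent of $U$ and satisfy the relations lying in $K$.

Independence is clear unless $W\subset K$. In that case let $U\ne U'$ be two choices. Choose a form $\xi$ on $U+U'$ that vanishes on $K\cap(U+U')$ but not on $U$ or $U'$. Choose $\ell\in U+U'$ outside $U\cup U'$ with $\xi(\ell)=1$. Then $U'$ is the graph of a form $h_0\in U^*$ with kernel $W_0=W$.

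By the surjectivity argument, there is a relation $z_0+\dots+z_r=0$ in $U$ with $z_0=x$ and $z_i\in\Psi(W_i)$. Scale $h_1,\dots,h_r$ generically. Both $\xi|_U$ and $\xi|_U+h_0$ have kernel $W$. Therefore $g_SW_i\subset\ker\xi$ only when $i=0$ and $S\subset\{0\}$. All the other terms of
$$0=\sum_S(-1)^{|S|}\sum_i[g_Sz_i]_{g_SU}$$
cancel in pairs, which leaves $[x]_U=[x]_{U'}$.

Finally, let $\sum z_i=0$ be a relation in $U\subset K$, and take $\ell\notin K$. Cancellation in pairs gives $\sum_S(-1)^{|S|}\sum_i[g_Sz_i]=0$. The inner sum vanishes for $S\neq\emptyset$, since then $g_SU\not\subset K$. So it vanishes for $S=\emptyset$. ∎

*Proof of Theorem 3.* Write $V=H\oplus\mathbb Re$, and put $\Theta(W)=I_W\otimes\Psi(W)$ for $W\subset H$. Apply (3) to all subspaces of $V$ not contained in $H$, and group them by their intersection with $H$. This identifies the kernel and cokernel of $\mathcal Z_k^\circ(V)\to\mathcal Z_k(V)$ with those of $\Theta^\circ(H)\to\Theta(H)$. Let $X$ be the cokernel or the kernel, in the stated range. We treat all cokernels first.

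Localize at $\mathfrak p\ne J$ and put $K=K_{\mathfrak p}$. For $W\not\subset K$ we have $\Theta(W)_{\mathfrak p}=R_{\mathfrak p}\otimes\Psi(W)$. So the cokernel vanishes at $\mathfrak p$ by Lemma 4.

For the kernel, it suffices by Lemma 4 to see that the terms with $W\not\subset K$ generate $\Theta^\circ(H)$. Any $W\subset K$ of codimension at least two in $H$ lies in such a term. If $K$ is a hyperplane, then $\Theta(K)$ is generated by its proper subspaces, by surjectivity for $K\oplus\mathbb Re$.

Thus Lemma 2 applies to $X$. The map fixing $H$ and halving $e$ acts as $\sigma_2/2$, so it is diagonalizable on $X$ with eigenvalues at least $1$. This holds for every decomposition $V=H\oplus\mathbb Re$. A basis of $V$ gives commuting maps of this kind whose product is $\frac12\mathrm{id}$. But $\frac12\mathrm{id}$ acts on $X$ by $2^{-k}<1$. Hence $X=0$. ∎

## 4. The stable theorem

**Theorem 5.** *The invariant $D_k$ identifies $\operatorname{colim}_n\mathcal E_k(n)$ with $\ker\nabla\subset\mathcal S_k$. The complex $(\mathcal S_*\otimes\Omega^\bullet,\nabla)$ is exact in positive degrees.*

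*Proof.* Let $\mathcal O$ be the category of Euclidean spaces and linear isometric embeddings. Following Djament and Vespa [DV], we use the homology $h_*(\Phi)=H_*(\mathcal O;\Phi)$ of this category. The colimit in the statement is $h_0(\mathcal Z_k)$. Orthogonal sum gives products on $h_*$. Put
$$B_{j,p}=h_p(\Lambda^j),\qquad\mathcal S_{i,p}=H_p(O(i);A(\mathbb R^i)).$$
The automorphism $-1$ shows that these vanish for odd $j$ and odd $i$ respectively.

*Step 1: a spectral sequence.* The functor $\mathcal A^{i,j}$ is the left Kan extension of $A(\mathbb R^i)\boxtimes\Lambda^j$ along the sum $O(i)\times\mathcal O\to\mathcal O$. Each component of the comma category over $V$ has a terminal object $(W,W^\perp)$, so it is also the derived Kan extension. Hence multiplication gives an isomorphism $\mathcal S_{i,*}\otimes B_{j,*}\cong h_*(\mathcal A^{i,j})$.

Lemma 1 now gives a multiplicative spectral sequence
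$$E^1=\mathcal S_{*,*}\otimes B\ \Longrightarrow\ h_*(\mathcal Z_*),$$
in which $h_p(\mathcal A^{i,j})$ has total degree $p-j$. By parity, $d_1=0$. The differential $d_2$ is a $B$-linear derivation that lowers $i$ by two.

*Step 2: $B$ is the free graded-commutative algebra on $B_{2,*}$.* This structure is suggested by Djament's computations [Dj], but here there is a short proof. The diagonal of $\mathcal O$ and the coproduct of $\Lambda^*$ make $B$ a graded-commutative Hopf algebra. It is connected because $\mathcal O$ has an initial object.

The composite $m\Delta$ is induced by the functor $V\mapsto V\oplus V$ and the coefficient map $\Lambda^*(\mathrm{diag})$. Since $\mathrm{diag}/\sqrt2$ is a natural transformation in $\mathcal O$, we get $m\Delta=2^{j/2}$ on $B_{j,*}$. But $m\Delta=2$ on indecomposables, so these all have $j=2$. Freeness is the Hopf–Leray theorem.

*Step 3: low degrees.* For $k=2$ the spectral sequence gives $B_{2,0}=0$ and an exact sequence
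$$\mathcal S_{2,1}\to B_{2,2}\to h_0(\mathcal Z_2)\to\mathcal S_2\xrightarrow{d_2}B_{2,1}\to0 .$$
The middle term of the exact complex $\mathcal A_2(\mathbb R^2)$ has no $O(2)$-homology. So $\mathcal S_{2,1}=H_2(O(2);\det)$, which vanishes because a reflection acts trivially on $H_2(SO(2))$.

By Theorem 3, $\mathcal E_2(3)$ surjects onto $h_0(\mathcal Z_2)$. Therefore (1) gives $B_{2,2}=0$ and $B_{2,1}=\Omega^1$, with $d_2=\vartheta$.

On $\mathcal S_k=\mathcal S_{k,0}$ we have $d_2=\nabla$. Indeed, (S2) gives a map of complexes
$$\mathcal A_k(V)\to\bigoplus_{\dim W=k-2}A(W)\otimes\mathcal A_2(V/W).$$
It is the identity in degree two. In degree zero it sends a cone $C$ to $\sum_F[F]\otimes[C/F]$. On the target, $d_2=1\otimes\vartheta$.

*Step 4: a Poincaré lemma.* Write $B=\Omega^\bullet\otimes B'$, where $B'$ is free on $B_{2,\ge3}$. Filter $E^2$ by powers of the ideal generated by $B_{2,\geq3}$. The associated graded differential is $\nabla'\otimes1$, with $\nabla'=\sum_\alpha\omega_\alpha\partial_\alpha$ acting on $\mathcal S_{*,*}\otimes\Omega^\bullet$. Here the $\omega_\alpha$ are a basis of $\Omega^1$. The $\partial_\alpha$ are derivations lowering $i$ by two, and they commute because $\nabla'^2=0$.

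Choose $\theta_\alpha\in\mathcal S_2$ with $d_2\theta_\alpha=\omega_\alpha$. Put $\kappa=\sum\theta_\alpha\,\partial/\partial\omega_\alpha$ and $\epsilon=\sum\theta_\alpha\partial_\alpha$. On forms of degree $r$ we have $\nabla'\kappa+\kappa\nabla'=\epsilon+r$. Moreover,
$$\epsilon(\epsilon-1)\cdots(\epsilon-s)=\sum\theta_{\alpha_0}\cdots\theta_{\alpha_s}\partial_{\alpha_0}\cdots\partial_{\alpha_s}$$
vanishes for $i\le2s$. So $\epsilon+r$ is invertible for $r>0$, and $\nabla'$ is exact in positive degrees.

The associated graded complex therefore has homology $\ker\nabla'\otimes B'$, with the kernel taken in $\mathcal S_{*,*}$. All generators of $B'$ have positive total degree. So in total degree at most zero, $E^3$ consists only of $\ker\nabla\subset\mathcal S_{*,0}$, which survives. ∎

## 5. Cancelling the last interval

It remains to prove that $\mathcal E_k(k+1)\to\mathcal E_k(k+2)$ is injective. For Euclidean $H$ of dimension $k+2$, let
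$$\operatorname{Rel}(H)=\ker\Bigl(\bigoplus_{U\text{ hyperplane}}\mathcal Z_k(U)\to\mathcal Z_k(H)\Bigr).$$
Call a relation *round* if all its hyperplanes are at distance $1$ from a single point $u$ with $|u|>1$.

**Theorem 6.** *Round relations span $\operatorname{Rel}(H)$.*

**Corollary 7.** *The map $\mathcal E_k(k+1)\to\mathcal E_k(k+2)$ is injective.*

*Proof.* This is a form of the classical reflection argument of Gerling and Sah [Sa2].

For Euclidean $U$ of dimension $k+1$ and $0\neq e\in U$, there is a retraction $r_{U,e}:\mathcal A^{k,0}(U)\to\mathcal Z_k(U)$ that is natural under isometries of the pair $(U,e)$. For $k=0$ it is the identity. In general, let $a_h$ be the residue of $a$ along $e+h$, for $h\in e^\perp$. Using (3), put
$$r_{U,e}(a)=\sum_{h\ne0}([h]-1)\otimes r_{e^\perp,h}(a_h).$$

Let $\phi$ be an invariant functional on $\mathcal Z_k(\mathbb R^{k+1})$, and let $(z_U)$ be a round relation. Let $u_U\ne0$ be the projection of $u$ to $U$. Summing over walls $W$, we get
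$$\sum_U\phi(z_U)=\sum_{U,W}\phi\bigl(r_{U,u_U}(z_{U,W})\bigr).$$
Each wall that occurs lies in exactly two hyperplanes $U,U'$ of the relation, and $z_{U,W}=-z_{U',W}$. The reflection in $W+\mathbb Ru$ exchanges $U$ and $U'$ while fixing $W$ and $u$. So the terms cancel in pairs. By Theorem 6, $\phi$ extends to an invariant functional on $\mathcal Z_k(H)$. ∎

We prove Theorem 6 by embedding $H$ in Minkowski space, where the obstruction acquires a larger symmetry group.

### 5.1. Fans in Minkowski space

Call a quadratic space *spacelike* if it is positive definite, and *null* if it is positive semidefinite with one-dimensional radical. Call it *Lorentzian* if it has signature $(d-1,1)$. Let $\mathcal A^+_k\subset\mathcal A_k$ be the subcomplex of summands with $W$ spacelike, and put $\mathcal Z_k^+=H^0(\mathcal A_k^+)$. For spacelike $W$, identify $V/W$ with $W^\perp$. **In sums over $L$ or $W$ below, these subspaces are spacelike.**

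**Lemma 8.** *Let $V$ be Lorentzian or null.*

*(a) The complex $\mathcal A_k^+(V)$ is exact in degrees at least two. It is also exact in degree one if $k<\dim V$.*

*(b) Let $H$ be a spacelike hyperplane and $1\le k<\dim V$. Alternatively, let $V$ be Lorentzian, $H$ a null hyperplane, and $1\le k<\dim H$. Then the following sequence is exact:*
$$0\to\mathcal Z^+_k(H)\to\mathcal Z^+_k(V)\to\bigoplus_{L\not\subset H}L\otimes\mathcal Z^+_{k-1}(V/L)\to V/H\otimes\mathcal Z^+_{k-1}(H)\to0.\tag{5}$$

*Proof.* Formula (4) holds for $\mathcal A^+$. Given finitely many spacelike $W\subsetneq H$, there is a line $L\not\subset H$ with every $W+L$ spacelike. If $H$ is spacelike, take $L=\mathbb R(e+u)$ with $e\perp H$ and $u\in H$ generic and large. If $H$ is null, add a suitable large vector of its radical to any vector outside $H$. So the last map of (5) is onto.

Part (a) now follows from (4) by induction on $\dim V$, using a spacelike $H$ and Lemma 1. Part (b) follows from (4) and $H^1(\mathcal A^+_k(H))=0$. ∎

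For a space $V$ of dimension $k+2\geq2$, consider the two-term complex
$$T(V)=\Bigl[\bigoplus_U\mathcal Z^+_k(U)\to\mathcal Z^+_k(V)\Bigr].$$
Here $U$ runs over null hyperplanes if $V$ is Lorentzian, and over spacelike hyperplanes if $V$ is spacelike or null. Write $\operatorname{Rel}(V)$ for the kernel and $\Pi(V)$ for the cokernel. We have $\Pi(V)=0$ if $\dim V=2$, and also, by Theorem 3, if $V$ is spacelike. Put $\Pi=0$ in dimension one.

Now let $V$ be Lorentzian of dimension $k+3$, and let $H$ be a spacelike or null hyperplane. For $L\not\subset H$, the linear isomorphism $V/L\cong H$ gives a map $T(V/L)\to T(H)$. Define
$$M(H)=\operatorname{Rel}(H)\Big/\sum_L\operatorname{im}\operatorname{Rel}(V/L).$$

Suppose $H$ is spacelike, with timelike unit normal $e$, and $L=\mathbb R(e+u)$. Then $|u|>1$. The null hyperplanes containing $L$ meet $H$ in hyperplanes at distance $1$ from $u$. So these images consist of round relations, and **it suffices to prove $M(H)=0$ for spacelike $H$.**

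Apply (5), with $k+1$ in place of $k$, to $V$ and to its null hyperplanes $N\neq H$.

If $H$ is null, then $N\mapsto N\cap H$ is a bijection onto the spacelike hyperplanes of $H$. So the quotient of $T(V)$ by the acyclic subcomplex $[\mathcal Z^+_{k+1}(H)\to\mathcal Z^+_{k+1}(H)]$ is the kernel of the surjection $\bigoplus L\otimes T(V/L)\to V/H\otimes T(H)$. We obtain an exact sequence
$$0\to V/H\otimes M(H)\to\Pi(V)\to\bigoplus_{L\not\subset H}L\otimes\Pi(V/L).\tag{6}$$

If $H$ is spacelike, let $\tau$ be the reflection in $H$, and let a superscript minus denote its $(-1)$-eigenspace. Each hyperplane of $H$ lies in two null hyperplanes, which $\tau$ exchanges. Also $\tau$ fixes $\mathcal Z_{k+1}(H)$ and negates $V/H$. So
$$0\to T(V)^-\to\Bigl(\bigoplus_{L\not\subset H} L\otimes T(V/L)\Bigr)^-\to T(H)\to0$$
is exact. Since $\Pi(H)=0$, this gives an exact sequence
$$0\to M(H)\to\Pi(V)^-\to\Bigl(\bigoplus_{L\not\subset H}L\otimes\Pi(V/L)\Bigr)^-\to0.\tag{7}$$

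### 5.2. Möbius invariance

Let $\Pi_0(V)\subset\Pi(V)$ be the common kernel of all residues.

**Proposition 9.** *The full group $SO(V)$ acts trivially on $\Pi_0(V)$.*

We need two lemmas. If $v_1,\dots,v_{k+2}$ span a space of dimension $k+1$ and sum to zero, then
$$F(v)=\sum_{i<j}\langle v_l\rangle_{l\ne i,j}$$
is a fan. We call it a *simplex fan*.

**Lemma 10.** *Let $\dim U=k+1$, and suppose that $0\ne y\in U$ lies in no wall of $z\in\mathcal Z_k(U)$. Then $z$ is a linear combination of simplex fans with the same property.*

*Proof.* The case $k=0$ is trivial. Write $U=U'\oplus\mathbb Ry$, and index the residues in (3) by points $p\in y+U'$. Then $z=\sum_p([p]-[p_0])\otimes z_p$ for any $p_0$. No wall of $z_p$ contains $y-p$. By induction, we may replace $z_p$ by a simplex fan $F(v)$ with this property. Take $p_0$ generic.

Write $p-p_0=\sum b_iv_i$, and put $p_j=p_0+\sum_{i\le j}b_iv_i$. Replace $v_j$ by the two vectors $p_j/b_j$ and $-p_{j-1}/b_j$. Comparing residues shows that $([p_j]-[p_{j-1}])\otimes F(v)$ is $b_j$ times the resulting simplex fan. Its walls are $U'$ and the spaces $\mathbb Rp_j+W$ and $\mathbb Rp_{j-1}+W$, for walls $W$ of $F(v)$.

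We may add a common constant to all the $b_i$. Modulo $W$, the point $p_j$ either equals $p$, equals $p_0$, or varies with this constant. So a generic constant makes all the walls avoid $y$. ∎

Realize $V$ as the space of functions $a|x|^2+b\cdot x+c$ on $E=\mathbb R^{k+1}$, with quadratic form $|b|^2-4ac$. The null hyperplanes are $N_x=\{f:f(x)=0\}$ and $N_\infty=\{a=0\}$. The group $O(V)$ acts on $E\cup\{\infty\}$ through the Möbius group. Each spacelike subspace of codimension two is $N_x\cap N_{x'}$ for a unique pair $\{x,x'\}$, which we call its *chord*.

Take $H=N_\infty$, the space of affine functions. Taking differentials identifies the first term of $T(H)$ with $R\otimes\mathcal Z_k(E^*)$, where $R=\mathbb R[E]$ acts by translations. The *edges* of a fan in $E^*$ are the lines in $E$ annihilated by its walls.

An element $\sum[x]\otimes z_x$ is a relation exactly when the following holds for every affine line $\ell$: the components of the $z_x$, $x\in\ell$, at the edge parallel to $\ell$ sum to zero. So $\operatorname{Rel}(H)$ lies in $J\otimes\mathcal Z_k(E^*)$ and is stable under all real dilations $\sigma_t$. Every line occurring in a relation contains at least two of its points. Hence $M(H)=\operatorname{Rel}(H)/\mathrm{Sph}$, where $\mathrm{Sph}$ is spanned by the relations whose points lie on a sphere.

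**Lemma 11.** *If $\mathfrak p\ne J$ and $z\in\mathcal Z_k(E^*)$ has no edge in $K_{\mathfrak p}$, then $1\otimes z\in\mathrm{Sph}_{\mathfrak p}$.*

*Proof.* Apply Lemma 10 to a generic form $y$ vanishing on $K_{\mathfrak p}$. We may then assume $z=F(v_1,\dots,v_n)$, with $n=k+2$. We complete $z$ to a relation on a sphere, using a version of the classical Möbius–Cox configuration.

There is a unique expression $|x|^2=\sum_{i<j}a_{ij}v_iv_j$, and evaluation on the edges shows that $a_{ij}\ne0$. For generic $\lambda\in\mathbb R^n$, let $\beta$ be the skew matrix with $\beta_{ij}=a_{ij}/(\lambda_i-\lambda_j)$ for $i<j$. Put
$$w_i=1+\sum_j\beta_{ij}v_j,\qquad f_i=v_iw_i.$$
Then $\sum f_i=0$ and $\sum\lambda_if_i=|x|^2+\sum\lambda_iv_i$. So the common zeros of the $f_i$ lie on a sphere.

Border $\beta$ skew-symmetrically by a column of ones. All principal Pfaffians of the bordered matrix are nonzero for generic $\lambda$, because different matchings have different poles. It follows that the system
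$$w_i=0\ \ (i\in S),\qquad v_j=0\ \ (j\notin S)$$
has a unique solution $x_S$ when $|S|$ is even, and none when $|S|$ is odd. Hence exactly one factor $u_l$ of each $f_l$ vanishes at $x_S$, and the forms $df_l(x_S)$ span $E^*$. Evaluating at $x_S$, put
$$F_S=\frac{F(df_1,\dots,df_n)}{\det(df_1,\dots,df_{n-1})}.$$

We claim that $\rho=\sum_S[x_S]\otimes F_S$ is a relation. The term of $F_S$ omitting $i,j$ is
$$\pm\frac{\langle du_l\rangle_{l\ne i,j}}{\det\bigl((du_l)_{l\ne i,j},\,df_i(x_S)\bigr)},$$
with a sign depending only on $i,j$. On the line $\{u_l=0:l\ne i,j\}$, the quadratic $f_i$ has the two simple roots $x_S$ and $x_{S\triangle\{i,j\}}$. Its derivatives there are opposite, so the two terms cancel. Thus $\rho\in\mathrm{Sph}$.

We have $x_\emptyset=0$, and $F_\emptyset$ is a nonzero multiple of $z$. The points $x_{\{i,j\}}$ lie on edges of $z$. If $a,b\in S$, then $x_S\to x_{S\smallsetminus\{a,b\}}$ as $\lambda_a\to\lambda_b$. So for generic $\lambda$, no $x_S$ with $S\neq\emptyset$ lies in $K_{\mathfrak p}$. A divisible group is not a finite union of proper subgroups, so there is $t\in\mathbb R$ with $1-[tx_S]\notin\mathfrak p$ for all $S\ne\emptyset$.

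Write $\prod_{S\ne\emptyset}(X-[tx_S])=\sum r_mX^m$. Since $\sigma_0\rho=0$, we obtain
$$\prod_{S\neq\emptyset}(1-[tx_S])\otimes F_\emptyset=\sum_mr_m\,\sigma_{mt}\rho\in\mathrm{Sph}.\qquad∎$$

*Proof of Proposition 9.* Represent $y\in\Pi_0(V)$ by a fan, and write each of its residues as a sum of fans in null hyperplanes. The walls that occur, pulled back to $V$, have finitely many chords $\{x_j,x_j'\}$. For $g\in O(V)$, the images of these chords serve for $gy$.

Under (6), $y$ is represented by the sum of the images of these decompositions in $T(H)$. Its edges are parallel to the chords with finite endpoints. So for $\mathfrak p\ne J$, Lemma 11 gives:

$(*)$ *The class $y$ vanishes at $\mathfrak p$ if none of these chords is parallel to $K_{\mathfrak p}$.*

We now move the chords. Let $\iota_a(x)=(x-a)/|x-a|^2$, where $a$ is not an endpoint, and put $u_j=\iota_ax_j-\iota_ax'_j$. By $(*)$, every prime containing the annihilator of $\iota_ay$ contains some $I_{\mathbb Ru_j}$. So for any $t$, a power of $\prod_j(1-[tu_j])$ kills $\iota_ay$. Hence $y$ is a linear combination of classes $g_my$. Here $m$ is a nonzero vector of nonnegative integers, $u(m)=\sum m_ju_j$, and
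$$g_m(x)=\iota_a^{-1}\bigl(\iota_ax+t\,u(m)\bigr).$$
Order the endpoints so that the $u_j$ lie in an open half-space, and take $t$ large. Then all endpoints of $g_my$ are finite. So we may assume that the endpoints of $y$ are finite.

Now order them so that the vectors $\bar u_j=x_j-x_j'$ lie in an open half-space, and put $\bar u(m)=\sum m_j\bar u_j$. Fix $\mathfrak p\ne J$, and let $s_w$ denote reflection in $w^\perp$. As $t\to\infty$, the direction of $g_mx_j-g_mx'_j$ tends to that of $s_{u(m)}u_j$. As $a\to\infty$ in a direction $w$, this tends to the direction of $s_ws_{\bar u(m)}\bar u_j$, which lies outside $K_{\mathfrak p}$ for suitable $w$.

So each condition $g_mx_j-g_mx_j'\in K_{\mathfrak p}$ is a proper algebraic condition on $(a,t)$. Choose $(a,t)$ avoiding these countably many conditions. Then $(*)$ applies to every $g_my$. Thus $\Pi_0(V)_{\mathfrak p}=0$.

The element $b_t:f(x)\mapsto tf(x/t)$ of $SO(V)$ acts on $V/H\otimes M(H)$ as $t^{-1}\sigma_t$. By Lemma 2, $\Pi_0(V)$ is a sum of spaces on which $b_t=t^r$ for all integers $t\neq0$, with $r\ge0$. Since $b_2$ is conjugate to $b_2^{-1}$ in $O(V)$, only $r=0$ occurs. Finally, $b_2$ normally generates the simple group $SO(V)^\circ$, and $b_{-1}$ lies in the other component of $SO(V)$. ∎

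### 5.3. Excluding the determinant character

The definite case of the next lemma is known; see [C2].

**Lemma 12.** *If $V$ is spacelike or Lorentzian of dimension $d$, then $H_j(O(V);\det)=0$ for $j<d/2$.*

*Proof.* This is clear for $d\le1$. For $d\ge2$, Lemmas 1 and 8 show that $\mathcal A_d^+(V)$ gives a left resolution of $\det V$. Its term in degree $w-1$ is $\bigoplus_{\dim W=w}A(W)\otimes\det(V/W)$. In the Lorentzian case we add a kernel in degree $d-1\ge d/2$.

The terms with $w$ odd have no homology. By Shapiro's lemma and induction, the others contribute only in degrees at least $w-1+(d-w)/2\ge d/2$. ∎

**Lemma 13.** *For Lorentzian $V$, we have $H_0(O(V);\Pi(V)\otimes\det)=0$.*

*Proof.* Let $\dim V=k+2$, and let $H$ be a spacelike hyperplane with normal $e$. We prove the following statement by induction on $k$. Suppose a functional $f$ on $\mathcal Z_k^+(V)$ transforms by $\det$ under $O(H)$ and kills all fans lying in spacelike hyperplanes. Then $f=0$. This suffices, since each such fan is fixed by a reflection. The case $k=0$ is trivial.

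By (5), $f$ is a functional on the kernel $Y$ of
$$\bigoplus_p\mathcal Z^+_{k-1}(V/\mathbb Rp)\to\mathcal Z_{k-1}(H),$$
where $p\in e+H$ is spacelike. Let $X$ be spanned by the elements $[p]\otimes z$, where $z\in\mathcal Z_{k-1}(U)$, the space $U$ is a hyperplane of $H$, and $U+\mathbb Rp$ is spacelike. By Theorem 3, $X$ surjects onto $\mathcal Z_{k-1}(H)$. Using one large generic $p'$, we see that $X\cap Y$ is spanned by differences $([p]-[p'])\otimes z$ of such generators.

If $p-p'\in U$, the difference comes from a fan in $U+\mathbb Rp$, so $f$ kills it. We may therefore assume that $p,p'\perp U$. The isometry equal to $-1$ on $U$ and $1$ on $U^\perp$ then multiplies the difference by $(-1)^{k-1}$. Its determinant is $(-1)^k$. So $f$ kills $X\cap Y$.

Extend $f$ to the whole direct sum by zero on $X$. The extension is unique, so it still transforms by $\det$. Its $p$-component satisfies the inductive hypothesis for $V/\mathbb Rp$ and the hyperplane $H\cap p^\perp$. Hence $f=0$. ∎

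*Proof of Theorem 6.* Let $H$ be a spacelike hyperplane of the Lorentzian space $V$. Assume inductively that $M$ vanishes on spacelike spaces of smaller dimension. For Lorentzian $U$ with $3\le\dim U\le\dim V$, the residues define a Koszul complex
$$C^w(U)=\bigoplus_{\dim W=w}\det W\otimes\Pi(U/W),\qquad H^0C(U)=\Pi_0(U).$$

*Step 1: the action on cohomology.* Let $\tau$ be the reflection in a spacelike hyperplane $H'\subset U$, and filter $C(U)$ by $\dim(W\cap H')$. The graded pieces are indexed by subspaces $W_0\subset H'$. Each is $\det W_0$ tensored with the two-term residue complex of $U/W_0$ along the lines outside $H'/W_0$. By (7) and induction, the $\tau$-odd cohomology of $C(U)$ is just $M(H')$, in degree zero. It vanishes if $\dim U<\dim V$.

By Proposition 9, $M=M(H)$ is the summand of $\Pi_0(V)$ on which $O(V)$ acts by $\det$. Let $Y^i(U)$ denote $H^iC(U)$, with this summand removed when $U=V$ and $i=0$.

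All the reflections $\tau$ act trivially on $Y^i(U)$. They generate a subgroup of index two in $O(U)$, which contains $-1$ exactly when $\dim U$ is odd. The element $-1$ acts on $C(U)$ by $(-1)^{\dim U}$. So $Y^i(U)=0$ in odd dimensions, and $Y^i(U)$ is a trivial representation in even dimensions.

*Step 2: if $\dim U=2m$ and $Y^i(U)\ne0$, then $i\le m-2$.* This is clear for $i=0$. Otherwise take $i$ maximal. Since the action is trivial, $Y^i(U)$ is the $O(U)$-hyperhomology of $C(U)$ in cohomological degree $i$.

By Shapiro's lemma and Lemma 12, $H_j(O(U);C^w)$ vanishes unless $w$ is even and $j\ge w/2$. Also $C^w=0$ for $w\geq2m-2$. So every nonzero contribution has $w-j\le m-2$.

*Step 3: recovering $\Pi(V)$.* Consider the double complex
$$\mathcal D=\bigoplus_{W\subset W'}\operatorname{St}(W)\otimes\det W'\otimes\Pi(V/W'),$$
graded by $\dim W'-\dim W$. One differential enlarges $W'$ by residues. The other shrinks $W$, as in $\mathcal A_{\dim W'}(W')$. By Lemma 1, the latter complex is exact for $W'\ne0$. So $\mathcal D$ is equivariantly quasi-isomorphic to $\Pi(V)$.

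Filtering by $\dim W$ instead gives the pieces $\bigoplus_WA(W)\otimes C(V/W)$. Thus the cone of $M\to\mathcal D$ is built from representations induced from $A(W)\otimes Y^i(V/W)$, placed in cohomological degree $i$. Here $\dim V/W=2m$ and $i\le m-2$.

Tensor with $\det$. By Lemma 12, these pieces have $O(V)$-homology only in total degrees at least $m-i\ge2$. Therefore
$$M=H_0(O(V);M\otimes\det)\cong H_0(O(V);\Pi(V)\otimes\det),$$
which is zero by Lemma 13. ∎

## 6. Conclusion

*Proof of Theorem A.* By Theorem 3 and Corollary 7, the map $\mathcal E_k(n)\to\mathcal E_k(n+1)$ is bijective for every $n>k$. By Theorem 5, $D_k$ therefore identifies $\mathcal E_k(n)$ with $\ker\nabla\subset\mathcal S_k$. Now apply (2). ∎

*Proof of Corollary B.* Multiplication by a unit interval preserves the $D_k$. Dimensions $2m-1$ and $2m$ have the same summands in Theorem A. This proves (i).

The Dehn complexes are the homogeneous parts of the cobar complex of $\bigoplus_n\mathcal P(E^n)$ over Sah's coalgebra of cones. The faces of $N_\sigma$ are the normal cones of the faces containing $\sigma$. So Theorem A identifies this comodule with a sum of copies of $\ker\nabla$, one for each $q=n-k\ge1$.

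By Theorem 5, $\mathcal S_*\otimes\Omega^\bullet$ is a cofree resolution of $\ker\nabla$. Its differential vanishes on the cogenerators $1\otimes\Omega^i$, which have $k=2i$. Hence $\Omega^i$ occurs once in degree $i$ for each dimension $n=2i+q$, and nothing else occurs. ∎
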